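# Fluctuations of block Gaussian matrices at every energy, without stability assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Diaz, Mingo and Belinschi computed the limiting second-order Cauchy transform of a block Gaussian matrix. We prove a finite-$N$ version of their theorem, with an arbitrary deterministic summand and with constants that depend only on the number of blocks. For centred irreducible models it holds down to the local eigenvalue spacing at every nonzero energy. For every model and every energy, we also show that the eigenvalue counting function equals its free prediction plus a Gaussian, up to an $O(1)$ error in Wasserstein distance. Its maximal deviation is $O(\log N)$. The last two statements extend to all selfadjoint polynomials in GUE and deterministic matrices.

## 1. Introduction

Let $N\ge2$, and let $W_1,\dots,W_r$ be independent $N\times N$ GUE matrices with entries of variance $1/N$. A *model of size $d$* consists of Hermitian matrices $A_j\in M_d$ and $B\in M_d\otimes M_N$. Put
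$$X=B+\sum_jA_j\otimes W_j,\qquad \mathcal X=B+\sum_jA_j\otimes s_j,\qquad \mathcal Sx=\sum_jA_jxA_j .$$
Here the $s_j$ are free standard semicircular elements, free from $M_N$, in a tracial von Neumann algebra $(\mathcal A,\tau)\supset M_N$. The block Gaussian matrices of [DMB] are the case $B=0$ with real symmetric $A_j$.

We identify $x\in M_d$ with $x\otimes1$ and write $\langle x\rangle$ for its unnormalised trace. Let $\Pi=\mathrm{id}\otimes\tau$ and $\operatorname{Tr}Y=N\langle\Pi Y\rangle$. On matrices, $\operatorname{Tr}$ is the usual trace.

### 1.1 Previous results

**Global scale.** For $B=0$, the main theorem of [DMB] gives a closed formula for the generating function $G_2(z,z')$ of the limiting covariances of traces of powers of $X$. It holds for large $|z|,|z'|$ and continues analytically off an interval. Global central limit theorems (CLTs) for smooth statistics are in [Gui, CN]. For polynomials in a Wigner matrix and a diagonal matrix, [BCDF] prove a CLT at fixed nonreal $z$. Their covariance already has the trace-logarithm form used below.

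**Small scales.** Krüger and Nemish [KN] prove a mesoscopic CLT for block matrices. They assume a flatness condition on $\mathcal S$, a bulk energy, and a scale $N^{-\alpha}$ with $\alpha<1$. See [EL] for other correlated models. The local law of [EKN] has error $N^{\varepsilon}/(N\operatorname{Im}z)$ and assumes a bounded and stable solution of the Dyson equation. For polynomials, [GHW] verify stability at all but finitely many bulk energies, and prove bulk universality in the noncomposite case. These papers allow non-Gaussian entries, which we do not treat.

**Counting functions.** Banna and Mai [BM] prove Kolmogorov rates $N^{-\alpha}$, with small $\alpha$, for the mean spectral distribution. They treat GUE polynomials, and block matrices under a flatness-type condition.

Sharp results are known for scalar models. For the GUE these include the mean rate $1/N$ [GT], the counting CLT [Gus], and the maximal deviation of order $\log N$ [CFLW]. Single-eigenvalue CLTs hold for Wigner-type matrices [LLS]. Local laws without logarithmic loss hold for Wigner matrices [CMS] and $\beta$-ensembles [BMP].

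### 1.2 New results

Let $\mathbb H=\{b\in M_d:\operatorname{Im}b>0\}$. For selfadjoint $Y$ and $b,b'\in\pm\mathbb H$, put
$$G_Y(b)=(b-Y)^{-1},\qquad g_Y(b)=\Pi G_Y(b),\qquad T_Y(b,b')x=\Pi[G_Y(b)\,x\,G_Y(b')].$$
To a point $b$ we attach
$$m=g_{\mathcal X}(b),\quad y=|\operatorname{Im}b|,\quad \mu=|\operatorname{Im}m|,\quad b_t=b-(1-t)\mathcal Sm,\quad y_t=|\operatorname{Im}b_t|=y+(1-t)\mathcal S\mu ,$$
for $0\le t\le1$. Primes denote the same objects at $b'$. By [HRS, BMS], $m$ is the unique solution in $\mp\mathbb H$ of the Dyson equation
$$m=g_B(b-\mathcal Sm).\tag{1}$$

Write $\|x\|_y=\|y^{-1/2}xy^{-1/2}\|$, and let $\operatorname{tr}$ be the trace of a linear map on $M_d$. Define
$$\Gamma(b,b')=-\operatorname{tr}\log\big(1-\mathcal ST_B(b_0,b_0')\big),$$
$$\theta(b)=\int_0^1\vartheta_t\,\mathrm dt,\qquad \vartheta_t=N^{-1}\langle y_t^{-1}\mathcal S(y_t^{-1})\rangle .$$
We will show that $\Gamma$ is holomorphic and that
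$$\theta(b)\le \frac{d}{N\lambda_{\min}(y\mu)}.\tag{2}$$

Let $\operatorname{dist}_2$ be the quadratic Wasserstein distance, and put $\mathcal W(Z)=\operatorname{dist}_2(Z,\mathcal N(0,\operatorname{Var}Z))$. Constants $C$ are absolute, and constants $C_d$ depend **only on $d$**.

**Theorem 1.** Put $\Delta(b;x)=\operatorname{Tr}x\,(G_X(b)-G_{\mathcal X}(b))$. Call $(b,x)$ *normalised* if $b\in\pm\mathbb H$ and $\|x\|_y\le1$. For every model and all normalised pairs:

(a) $\|\Delta(b;x)\|_{L^p}\le(dp)^C$ for all $p\ge2$.

(b) $\big|\mathbb E[\Delta\Delta']-\mathbb E\Delta\,\mathbb E\Delta'-D_bD_{b'}\Gamma[x,x']\big|\le C_d\,(\theta(b)+\theta(b'))$, where $\Delta=\Delta(b;x)$ and $\Delta'=\Delta(b';x')$.

(c) $\mathcal W\big(\operatorname{Re}\sum_k\Delta(b^{(k)};x^{(k)})\big)\le C_d\sum_k\theta(b^{(k)})^{1/2}$ for every finite family.

For scalar $b=z$, part (a) is a local law with error $C_d/(N|\operatorname{Im}z|)$ at every nonreal $z$. For $B=0$, part (b) reads
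$$\Big|\operatorname{Cov}\big(\operatorname{Tr}G_X(z),\operatorname{Tr}G_X(z')\big)-\partial_z\partial_{z'}\Gamma(z,z')\Big|\le C_d\,\frac{\theta(z)+\theta(z')}{|\operatorname{Im}z\,\operatorname{Im}z'|}.\tag{3}$$

For large $|z|,|z'|$, the function $\partial_z\partial_{z'}\Gamma$ is the $G_2$ of [DMB]. To see this, let $f$ be a resolvent minus one of its Taylor polynomials. The Gaussian Poincaré inequality bounds $\limsup_N\operatorname{Var}\operatorname{Tr}f(X)$ by a constant times $\sup_{\operatorname{spec}\mathcal X}|f'|^2$, which tends to $0$ with the degree. So the limit of the covariance in (3) is their power series.

Next, let $n_Y(E)=\operatorname{Tr}1_{(E,\infty)}(Y)$ and $h(E)=n_X(E)-n_{\mathcal X}(E)$.

**Theorem 2.** For every model and every $E\in\mathbb R$:

(a) $\mathcal W(h(E))\le C_d$. In particular $|\mathbb Eh(E)|\le C_d$. For fixed $d$, the CLT for $n_X(E)$ holds along every sequence of models and energies whose variance diverges.

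(b) $\mathbb P(|h(E)|>u)\le C_d\exp\big(-u^2/(C_d\log N)\big)$ for $u>0$, and $\mathbb E\sup_E|h(E)|\le C_d\log N$.

The orders in $N$ are sharp already for the GUE. The counting function is integer-valued, its bulk variance is of order $\log N$ [Gus], and so is its maximal deviation [CFLW].

**Corollary 3.** Let $P$ be a selfadjoint noncommutative polynomial.

(a) Theorem 2 holds for $h=n_{P(W,D)}-n_{P(s,D)}$, for any tuple $D$ of deterministic Hermitian matrices, with constants depending only on $P$. Thus the Kolmogorov distance to the free law is $O(1/N)$ for the mean spectral distribution. For the empirical distribution it has expectation $O(\log N/N)$.

(b) Fix either a polynomial $P(W)$, or matrices $A_0,\dots,A_r$ with $B=A_0\otimes1$. For every $E\in\mathbb R$ there is a rational number $\gamma(E)\ge0$ such that
$$\operatorname{dist}_2\big(\pi h(E),\,\mathcal N(0,\gamma(E)\log N)\big)=O(1)\qquad(N\to\infty).$$

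Call a model with $B=0$ *irreducible* if the $A_j$ are not all zero and have no common nontrivial invariant subspace. Every matrix of [DMB] is unitarily equivalent to a direct sum of irreducible models and a zero block. Put $\rho(z)=\langle\mu(z)\rangle/(\pi d)$, the harmonic extension of the density of states.

**Corollary 4.** Fix an irreducible model. For nonreal $z$ in any compact subset of $\mathbb C\setminus\{0\}$,
$$\theta(z)=O\big(1/(N|\operatorname{Im}z|\,\rho(z))\big).$$
If $E\ne0$ and $\liminf_{\eta\downarrow0}\rho(E+i\eta)>0$, then $\gamma(E)=1/2$.

Thus (3) and the CLT apply as soon as $N|\operatorname{Im}z|\rho(z)\to\infty$, in the bulk, at edges and at cusps. This scale is optimal. For $z=E+i\eta$ with $\eta>0$ we have $-\operatorname{Im}\Delta(z;\eta)\ge-\pi dN\eta\rho(z)$, which excludes a nondegenerate Gaussian limit when $N\eta\rho$ stays bounded. For other models we do not claim that smallness of $\theta$ is necessary.

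**Method.** We use the method of characteristics [HL, SW] and the upper triangular matrix trick of noncommutative function theory. Two ideas replace the usual stability analysis. The first is a matrix-valued local eigenvalue spacing, found by minimisation (Lemma 5). The second is an inequality that bounds the worst error in size $d$ by the $2/3$ power of the worst error in size $2d$ (Proposition 10).

## 2. Deterministic preliminaries

Statements on $-\mathbb H$ follow from those on $\mathbb H$ by taking adjoints. For $G=G_Y(b)$ we have
$$GyG^*=G^*yG=|\operatorname{Im}G|,\qquad \|y^{1/2}Gy^{1/2}\|\le1.\tag{4}$$
Put $\nu=|\operatorname{Im}g_Y(b)|$ and $\nu'=|\operatorname{Im}g_Y(b')|$. By (4) and Cauchy–Schwarz, for $u,v\in\mathbb C^d$,
$$|u^*(\mathcal ST_Y(b,b')x)v|\le\|y^{-1/2}xy'^{-1/2}\|\,(u^*\mathcal S(\nu)u)^{1/2}(v^*\mathcal S(\nu')v)^{1/2}.\tag{5}$$
Both $\mathcal S$ and $T_Y(b,b)$ are symmetric for the bilinear form $\langle xx'\rangle$.

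With $\|\cdot\|_1$ the trace norm, define
$$|\delta|_y=N\|y^{1/2}\delta y^{1/2}\|_1=\sup_{\|x\|_y\le1}N|\langle x\delta\rangle|,\qquad \Psi(b)=|g_X(b)-m|_y .$$
By (4), $\Psi(b)\le2dN$.

**Logarithms.** Let $L_Y(b)=\operatorname{Tr}\log(b-Y)$, with the principal branch, and let $\Xi=L_X-L_{\mathcal X}$. Then $DL_Y(b)[x]=N\langle xg_Y(b)\rangle$, so $\Delta(b;x)=D\Xi(b)[x]$. Moreover
$$L_{\mathcal X}(b)=L_B(b_0)+\tfrac N2\langle m\,\mathcal Sm\rangle.\tag{6}$$
Indeed, by (1) both sides have derivative $x\mapsto N\langle xm\rangle$, and their difference tends to $0$ at $b=is$ as $s\to\pm\infty$.

**Congruences.** For $a>0$ in $M_d$, differentiating along the path $a^s$ gives
$$L_{aYa}(aba)=L_Y(b)+2N\log\det a .$$
Taking $a=y^{-1/2}$ shows that $\operatorname{Re}L_Y(b)\ge N\log\det y$. The substitution $(B,A_j,b)\mapsto(aBa,aA_ja,aba)$ preserves $\Xi$, $\theta$ and the spectrum of $y\mu$. The choice $a=\mu^{1/2}$ normalises $\mu$ to $1$.

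*Proof of (2).* Normalise $\mu=1$, and put $\kappa=\lambda_{\min}(y)$ and $S=\mathcal S1$. On positive matrices, $v\mapsto\langle v\,\mathcal Sv\rangle$ is increasing and at most $\langle v^2S\rangle$. Hence
$$N\theta\le\int_0^1\langle S(\kappa+sS)^{-2}\rangle\,\mathrm ds\le d/\kappa .\qquad\square$$

**Circles.** For normalised $(b,x)$, put $b^\zeta=b+\zeta x/2$. This lies in the same half-plane as $b$ for $|\zeta|<2$. Write $\operatorname{avg}$ for the average over $|\zeta|=1$. For holomorphic $F$,
$$DF(b)[x]=2\operatorname{avg}\bar\zeta F(b^\zeta)=4i\operatorname{avg}\bar\zeta\operatorname{Im}F(b^\zeta).\tag{7}$$
The matrices $\mu(b^\zeta)$ and $y_t(b^\zeta)$ are positive and harmonic in $\zeta$. So Harnack's inequality gives, for $|\zeta|=1$,
$$\mu(b^\zeta)\le3\mu(b),\qquad y_t(b^\zeta)\ge y_t(b)/3,\qquad\theta(b^\zeta)\le9\theta(b).\tag{8}$$

**Lemma 5.** For $c\in\mathbb H$ and $0<K<N$, there is $w>0$ such that $b=c+iw$ satisfies $N\mu(b)=Kw^{-1}$. Consequently $N\langle w\mu(b)\rangle=dK$ and $\theta(b)\le d/K$.

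*Proof.* Choose $\varepsilon>0$ with $\operatorname{Im}c\ge\varepsilon$. Then
$$\operatorname{Re}L_{\mathcal X}(c+iw)-K\log\det w\ \ge\ N\log\det(\varepsilon+w)-K\log\det w .$$
The right side tends to $+\infty$ when an eigenvalue of $w$ tends to $0$ or $\infty$. So the left side has a minimiser. Its derivative in a Hermitian direction $x$ is $\langle x(N\mu(b)-Kw^{-1})\rangle$, which must vanish there. The bound on $\theta$ follows from (2) and $y\ge w$. $\square$

**Lemma 6.** Let $c\in\mathbb H$, $w>0$ and $\|\beta-c-iw\|_w\le\frac12$. For selfadjoint $Y$ and $g=g_Y(\beta)$,
$$\big|\operatorname{Im}\big(L_Y(c)-L_Y(\beta)-N\langle(c-\beta)g\rangle\big)\big|\le CN\langle w\,|\operatorname{Im}g|\rangle .$$
In particular, for $b=c+iw$,
$$|\operatorname{Im}\Xi(c)-\operatorname{Im}\Xi(b)|\le C\big(N\langle w\mu(b)\rangle+\Psi(b)\big).\tag{9}$$

*Proof.* Put $G=G_Y(\beta)$ and $Q=w^{-1/2}(\beta-c)Gw^{1/2}$. The segment from $\beta$ to $c$ lies in $\mathbb H$, so $1-sQ$ is invertible for $0\le s\le1$. Thus the spectrum of $Q$ avoids $[1,\infty)$.

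Integrating $DL_Y$ along the segment shows that the quantity to be bounded is $|\operatorname{Im}\operatorname{Tr}f(Q)|$, where $f(\lambda)=\log(1-\lambda)+\lambda$. We have $|\operatorname{Im}f(\lambda)|\le C|\lambda|^2$. This follows from Taylor's formula for $|\lambda|\le\frac12$, and from $|\operatorname{Im}f|\le\pi+|\lambda|$ otherwise.

By Brown's theorem [Br], there is a positive measure $\omega$ on the spectrum of $Q$ with $\operatorname{Tr}f(Q)=\int f\,\mathrm d\omega$ for holomorphic $f$, and with $\int|\lambda|^2\mathrm d\omega\le\operatorname{Tr}QQ^*$. Since $\|\beta-c\|_w\le\frac32$ and $w\le2\operatorname{Im}\beta$, (4) gives
$$\operatorname{Tr}QQ^*\le\tfrac94\operatorname{Tr}(wGwG^*)\le\tfrac92N\langle w\,|\operatorname{Im}g|\rangle .$$

For (9), apply this to $X$ and $\mathcal X$ with $\beta=b$. Since $\|w\|_y\le1$, we have $N|\langle w(g_X(b)-m)\rangle|\le\Psi(b)$. $\square$

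**Doubling.** Choose signs $\iota,\iota'$ with $\iota b,\iota'b'\in\mathbb H$, and put $\hat Y=\iota Y\oplus\iota'Y$. Then $\hat X$ is a model of size $2d$ with free model $\hat{\mathcal X}$. Block triangular inversion gives
$$\hat b=\begin{pmatrix}\iota b&-x\\0&\iota'b'\end{pmatrix},\qquad g_{\hat Y}(\hat b)=\begin{pmatrix}\iota g_Y(b)&\iota\iota'\,T_Y(b,b')x\\0&\iota'g_Y(b')\end{pmatrix}.\tag{10}$$
If $\|y^{-1/2}xy'^{-1/2}\|\le1$, then $\operatorname{Im}\hat b\ge\frac12(y\oplus y')$.

Let $\mathcal X_t=B+\sqrt t\sum_jA_j\otimes s_j$. Since $b_t-t\mathcal Sm=b_0$, uniqueness in (1) gives
$$g_{\mathcal X_t}(b_t)=m.\tag{11}$$

**Lemma 7.** The function $\Gamma$ is holomorphic, and $|D_bD_{b'}\Gamma[x,x']|\le Cd^2$ for normalised pairs. Moreover
$$\Gamma(b,b')=\int_0^1\operatorname{tr}\big(\mathcal ST_{\mathcal X_t}(b_t,b_t')\big)\,\mathrm dt .$$

*Proof.* Put $T=T_B(b_0,b_0')$. We have $\mathcal S\mu<y_0$ and $\mathcal S\mu'<y_0'$. By (5), $\mathcal ST$ is a strict contraction for the norm $\|y_0^{-1/2}xy_0'^{-1/2}\|$. Hence $\Gamma$ is holomorphic and $|\operatorname{Im}\Gamma|\le\pi d^2/2$. Applying the second formula of (7) in $b$, and then the first in $b'$, bounds the derivative.

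Put $\mathcal T=T_{\mathcal X_t}(b_t,b_t')$. By (10), the upper right block of the Dyson equation for $\hat{\mathcal X}_t$ reads $\mathcal T=T(1+t\mathcal S\mathcal T)$. Therefore $\mathcal S\mathcal T=(1-t\mathcal ST)^{-1}\mathcal ST$. Take the trace and integrate in $t$. $\square$

## 3. The flow

Let $X_t=B+\sum_jA_j\otimes W_j(t)$, where the $W_j(t)$ are independent Hermitian Brownian motions with $W_j(1)=W_j$. Then $X_t$ is a model with coefficients $\sqrt tA_j$ and free model $\mathcal X_t$.

Write $\operatorname{Tr}_d$ for the partial trace over $M_d$. The Itô rules are
$$\mathrm dX\,Z\,\mathrm dX=\mathcal S(\Pi Z)\,\mathrm dt,$$
$$\operatorname{Tr}(Z\,\mathrm dX)\operatorname{Tr}(Z'\mathrm dX)=\sum_j\tau\big(\operatorname{Tr}_d(A_jZ)\operatorname{Tr}_d(Z'A_j)\big)\mathrm dt=\operatorname{tr}\big(x\mapsto\mathcal S\Pi(ZxZ')\big)\,\mathrm dt.\tag{12}$$
The last equality follows by computing the trace in the basis of matrix units. All brackets below are bilinear.

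Fix $b$ and put
$$G_t=G_{X_t}(b_t),\quad\delta_t=\Pi G_t-m,\quad\Psi_t=|\delta_t|_{y_t},\quad T_t=T_{X_t}(b_t,b_t),\quad\mathcal T_t=T_{\mathcal X_t}(b_t,b_t).$$
By (11), $\Psi_t$ is the quantity $\Psi$ for the model $X_t$ at the point $b_t$. Also
$$\sum_j\|A_j\|_{y_t}^2\le N\vartheta_t,\qquad\text{hence}\qquad\|\mathcal S\delta\|_{y_t}\le\vartheta_t|\delta|_{y_t}\quad(\delta\in M_d).\tag{13}$$

Itô's formula gives $\delta_0=0$ and
$$\mathrm d\delta_t=\Pi(G_t\,\mathrm dX_t\,G_t)+T_t\mathcal S\delta_t\,\mathrm dt,\tag{14}$$
$$\mathrm dL_{X_t}(b_t)=-\operatorname{Tr}(G_t\,\mathrm dX_t)+\tfrac N2\big(\langle m\,\mathcal Sm\rangle-\langle\delta_t\,\mathcal S\delta_t\rangle\big)\mathrm dt .$$
By (6) and (13),
$$\Xi(b)=M_1(b)+R(b),\qquad M_t(b)=-\int_0^t\operatorname{Tr}(G_s\,\mathrm dX_s),\qquad|R(b)|\le\int_0^1\vartheta_t\Psi_t^2\,\mathrm dt.\tag{15}$$

The integrands are bounded, so (7) and the stochastic Fubini theorem give
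$$\Delta(b;x)=M_1(b;x)+2\operatorname{avg}\bar\zeta R(b^\zeta),\tag{16}$$
where
$$M_t(b;x)=2\operatorname{avg}\bar\zeta M_t(b^\zeta)=\int_0^t\operatorname{Tr}(G_sx_sG_s\,\mathrm dX_s),\qquad x_s=Db_s[x].$$
Differentiating (11) gives $Dm[x]=-\mathcal T_sx_s$. Hence
$$\dot x_s=-\mathcal S\mathcal T_sx_s,\qquad x_1=x.\tag{17}$$

For fixed $N$, define
$$\psi(d,p)=1+\sup\|\Psi(b)\|_{L^p}\le1+2dN,$$
where the supremum is over all models of size $d$ and all $b\in\mathbb H$. This is increasing in $p$. Direct sums show that $\psi(d,p)\le\psi(2d,p)$.

We also need the two-resolvent error
$$\Phi_t(b,b')=N\sup_{\|x\|\le1}\Big\|y_t^{1/2}\big[(T_{X_t}-T_{\mathcal X_t})(b_t,b_t')\,(y_t^{1/2}xy_t'^{1/2})\big]y_t'^{1/2}\Big\|_1 .$$

**Lemma 8.** We have $\|\Phi_t(b,b')\|_{L^p}\le2d^4\psi(2d,p)$ and
$$\big\|[M(b),M(b')]_1-\Gamma(b,b')\big\|_{L^p}\le Cd^6\,\psi(2d,p)\sqrt{\theta(b)\theta(b')}.$$
For normalised pairs, the same bound holds for $[M(b;x),M(b';x')]_1-D_bD_{b'}\Gamma[x,x']$.

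*Proof.* Let $e,e'$ be matrix units. Apply (10) to $X_t$ and $\mathcal X_t$ at $(b_t,b_t')$, with $x=y_t^{1/2}ey_t'^{1/2}$. Test against the matrix whose only nonzero block is $y_t'^{1/2}e'y_t^{1/2}$, in the lower left corner. This test matrix has $\|\cdot\|_{\operatorname{Im}\hat b}$-norm at most $2$. Summing over the $d^4$ pairs $(e,e')$ proves the first bound.

By (12) and Lemma 7, the difference in the second bound equals
$$\int_0^1\operatorname{tr}\big(\mathcal S(T_{X_t}-T_{\mathcal X_t})(b_t,b_t')\big)\,\mathrm dt .$$
Conjugate the map inside the trace by $x\mapsto y_t^{1/2}xy_t'^{1/2}$. By (13), the integrand has modulus at most
$$d^2N^{-1}\Phi_t\sum_j\|A_j\|_{y_t}\|A_j\|_{y_t'}\le d^2\Phi_t\sqrt{\vartheta_t\vartheta_t'} .$$
Minkowski's inequality and Cauchy–Schwarz give the second bound. The last claim follows by averaging over two circles, using (7) and (8). $\square$

The next lemma replaces a stability assumption. It holds path by path.

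**Lemma 9.** Let $F_t$ be continuous, $\dot\xi_t=T_t\mathcal S\xi_t+F_t$ and $\xi_0=0$. Then
$$|\xi_t|_{y_t}\le e^{I_t}\int_0^t|F_s|_{y_s}\mathrm ds,\qquad I_t=\int_0^t\vartheta_s\Psi_s\,\mathrm ds .$$

*Proof.* Fix $t$ and $k_t\in M_d$ with $\|k_t\|_{y_t}\le1$. Solve $\dot k_s=-\mathcal ST_sk_s$ backwards on $[0,t]$. By symmetry of $\mathcal S$ and $T_s$,
$$\langle k_t\xi_t\rangle=\int_0^t\langle k_sF_s\rangle\,\mathrm ds .$$
It therefore suffices to prove $\|k_s\|_{y_s}\le e^{I_t}$.

For $a>0$, the bound $\|k\|_a\le\alpha$ is equivalent to $|u^*kv|\le\frac\alpha2(u^*au+v^*av)$ for all $u,v$. Put $\nu_s=|\operatorname{Im}\Pi G_s|$. Then (5) gives, for $0<\varepsilon\le s$,
$$\|k_s+\varepsilon\mathcal ST_sk_s\|_{y_s+\varepsilon\mathcal S\nu_s}\le\|k_s\|_{y_s}.$$
By (13), $\mathcal S\nu_s\le\mathcal S\mu+\vartheta_s\Psi_sy_s$. Since $y_{s-\varepsilon}=y_s+\varepsilon\mathcal S\mu$, we get
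$$y_s+\varepsilon\mathcal S\nu_s\le(1+\varepsilon\vartheta_s\Psi_s)\,y_{s-\varepsilon}.$$
Thus $\|k_{s-\varepsilon}\|_{y_{s-\varepsilon}}\le(1+\varepsilon\vartheta_s\Psi_s)\|k_s\|_{y_s}+o(\varepsilon)$. The function $s\mapsto\|k_s\|_{y_s}$ is Lipschitz, so Gronwall's inequality finishes the proof. $\square$

## 4. The local law

**Proposition 10.** For $p\ge2$, we have $\psi(d,p)\le(dp)^C\,\psi(2d,24p)^{2/3}$.

*Proof.* Write $\lesssim$ for inequality up to a factor $(dp)^C$. Put $\Lambda=\psi(2d,24p)\ge1$ and $K=\Lambda^{2/3}$. If $K\ge N$, then $\psi(d,p)\le3dK$ and we are done. Assume $K<N$.

**Step 1: if $\theta(b)\le9d/K$, then $\|\Psi(b)\|_{L^p}\lesssim\Lambda^{1/2}$.**

Let $\delta^0$ solve (14) with the deterministic coefficient $\mathcal T_t$ in place of $T_t$:
$$\mathrm d\delta_t^0=\Pi(G_t\,\mathrm dX_t\,G_t)+\mathcal T_t\mathcal S\delta_t^0\,\mathrm dt,\qquad\delta_0^0=0 .$$
Put $a_t=|\delta_t^0|_{y_t}$. By (17) and the product rule, $N\langle x\delta_1^0\rangle=M_1(b;x)$.

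The complex conjugate of $M(b;x)$ is $M(b^*;x^*)$. By Lemmas 7 and 8, for normalised $(b,x)$ the bracket of these two martingales has $L^{12p}$ norm $\lesssim1+\Lambda\theta(b)\lesssim\Lambda^{1/3}$. Apply the Burkholder–Davis–Gundy inequality, whose constant in $L^q$ is at most $Cq$. Summing over the $d^2$ entries of $y^{1/2}\delta_1^0y^{1/2}$ gives
$$\|a_t\|_{L^{24p}}\lesssim\Lambda^{1/6}\tag{18}$$
for $t=1$. For $t<1$, apply the same argument to the flow $(X_{ts})_{0\le s\le1}$ at the point $b_t$. Its characteristic is $s\mapsto b_{ts}$, and its parameter $\theta$ equals $\int_0^t\vartheta_s\,\mathrm ds\le\theta(b)$. So (18) holds for all $t$.

The difference $\xi=\delta-\delta^0$ satisfies the equation of Lemma 9 with $F_t=(T_t-\mathcal T_t)\mathcal S\delta_t^0$. By (13), $|F_t|_{y_t}\le\Phi_t(b,b)\vartheta_ta_t$. Hence
$$\Psi_t\le a_t+e^{I_t}J,\qquad J=\int_0^1\vartheta_t\,\Phi_t(b,b)\,a_t\,\mathrm dt.\tag{19}$$
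By Lemma 8, (18) and Hölder's inequality,
$$\|J\|_{L^{12p}}\lesssim\Lambda^{-2/3}\cdot\Lambda\cdot\Lambda^{1/6}=\Lambda^{1/2}.$$

Put $Q=\int_0^1\vartheta_ta_t\,\mathrm dt+e\,\theta(b)J$. Then $\|Q\|_{L^{12p}}\lesssim\Lambda^{-1/6}$. If $I$ reaches the value $1$ at some time $t$, then integrating (19) against $\vartheta$ on $[0,t]$ gives $1\le Q$. So $I_1<1$ on the event $\{Q<1\}$. On the whole probability space we therefore have
$$\Psi_1\le a_1+eJ+\Psi_1Q^6 .$$
Finally,
$$\|\Psi_1Q^6\|_{L^p}\le\|\Psi_1\|_{L^{2p}}\|Q\|_{L^{12p}}^6\lesssim\Lambda\cdot\Lambda^{-1}=1 .$$
This proves Step 1.

**Step 2: arbitrary points.**

Let $c\in\mathbb H$ and $\|x\|_{\operatorname{Im}c}\le1$. Take $b=c+iw$ from Lemma 5. The pair $(b,x)$ is normalised. By (8), Step 1 applies to $b$ and to every $b^\zeta=c^\zeta+iw$ with $|\zeta|=1$. By (8) and (9),
$$|\operatorname{Im}\Xi(c^\zeta)-\operatorname{Im}\Xi(b^\zeta)|\le C\big(dK+\Psi(b^\zeta)\big).$$
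The second formula of (7) now gives
$$|\Delta(c;x)|\le\Psi(b)+CdK+C\operatorname{avg}\Psi(b^\zeta).$$
Hence $\|\Delta(c;x)\|_{L^p}\lesssim K$. Summing over $d^2$ entries gives $\|\Psi(c)\|_{L^p}\lesssim K$. $\square$

**Proof of Theorem 1(a).** Iterating Proposition 10 gives, for every $n$,
$$\psi(d,p)\le(1+2^{n+1}dN)^{(2/3)^n}\prod_{k<n}(48^kdp)^{C(2/3)^k}.$$
As $n\to\infty$, the first factor tends to $1$. The product is at most $(dp)^{C'}$ for an absolute constant $C'$. $\square$

## 5. Gaussian approximation

We now know that $\psi(d,4)$ and $\psi(2d,4)$ are at most $C_d$. By (8), (15) and (16),
$$\|\Xi(b)-M_1(b)\|_{L^2}+\|\Delta(b;x)-M_1(b;x)\|_{L^2}\le C_d\,\theta(b).\tag{20}$$
The bracket errors in Lemma 8 are at most $C_d\sqrt{\theta(b)\theta(b')}$ in $L^2$.

We use two standard facts. First, let $M$ be a real continuous square-integrable martingale with $M_0=0$, and let $v\ge0$. Then
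$$\operatorname{dist}_2(M_1,\mathcal N(0,v))^2\le\mathbb E\big|[M]_1-v\big|.\tag{21}$$
Indeed, by the Dambis–Dubins–Schwarz theorem, $M_1=\mathsf B_{[M]_1}$ for a Brownian motion $\mathsf B$ in a filtration for which $[M]_1$ is a stopping time. The right side of (21) equals $\mathbb E|\mathsf B_{[M]_1}-\mathsf B_v|^2$.

Second, if $\operatorname{dist}_2(Z,\mathcal N(0,v))\le\varepsilon$, then $|\sqrt{\operatorname{Var}Z}-\sqrt v|\le\varepsilon$, and so $\mathcal W(Z)\le2\varepsilon$.

**Proof of Theorem 1(b).** If $\theta(b)+\theta(b')>1$, use part (a) and Lemma 7. Otherwise, part (a) and (20) show that replacing $\Delta,\Delta'$ by $M_1(b;x),M_1(b';x')$ changes the covariance by at most $C_d(\theta(b)+\theta(b'))$. The covariance of the martingales is their expected bracket. Now apply Lemma 8. $\square$

**Proof of Theorem 1(c).** Write $\theta_k=\theta(b^{(k)})$. By part (a), a term with $\theta_k>1$ can be dropped at an $L^2$ cost of $C_d\le C_d\sqrt{\theta_k}$. By (20), each other term can be replaced by its martingale at a cost of $C_d\sqrt{\theta_k}$. By Lemma 8, the real part of the sum of these martingales has bracket within $C_d(\sum_k\sqrt{\theta_k})^2$ of its mean in $L^1$. Apply (21). $\square$

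**Proof of Theorem 2(a).** Put
$$\sigma^2(b)=\tfrac12\big(\Gamma(b,b^*)-\operatorname{Re}\Gamma(b,b)\big).$$
This is nonnegative. By Lemma 7 and the algebraic identity in (12), it equals
$$\int_0^1\sum_j\tau\Big[\big(\operatorname{Im}\operatorname{Tr}_d(A_jG_{\mathcal X_t}(b_t))\big)^2\Big]\mathrm dt .$$

By Lemma 8, $\mathbb E\big|[\operatorname{Im}M(b)]_1-\sigma^2(b)\big|\le C_d\theta(b)$. Combine this with (9), (20) and (21). For all $c\in\mathbb H$, $w>0$ and $b=c+iw$, we obtain
$$\operatorname{dist}_2\big(\operatorname{Im}\Xi(c),\mathcal N(0,\sigma^2(b))\big)\le C_d\big(1+\theta(b)+N\langle w\mu(b)\rangle\big).\tag{22}$$
Choose $w$ by Lemma 5 with $K=1$. The right side is then at most $C_d$, so $\mathcal W(\operatorname{Im}\Xi(c))\le C_d$.

Finally take $c=c_\varepsilon:=E+\varepsilon+i\varepsilon^2$. As $\varepsilon\downarrow0$, the function $\arg(c_\varepsilon-\lambda)$ converges boundedly to $\pi1_{\lambda>E}$ for every real $\lambda$. Hence $\operatorname{Im}\Xi(c_\varepsilon)\to\pi h(E)$ pointwise and in $L^2$. $\square$

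## 6. Tails: proof of Theorem 2(b)

We show that for $c\in\mathbb H$ and $1+\sqrt{\log N}\le K<N$,
$$\mathbb P\big(|\operatorname{Im}\Xi(c)|>C_dK\big)\le C_d\exp\big(-K^2/(C_d\log N)\big).\tag{23}$$
For smaller $K$ the bound is trivial. For $K\ge N$ it follows from $|\operatorname{Im}\Xi|\le\pi dN$.

Take $b=c+iw$ from Lemma 5. After a congruence, we may assume $\mu(b)=1$ and $w=\kappa:=K/N$.

**A random characteristic.** Following [SW], solve
$$\dot\beta_t=\mathcal Sg_t,\qquad\beta_0=b_0,$$
where in this section $G_t=G_{X_t}(\beta_t)$ and $g_t=\Pi G_t$. The drift in Itô's formula cancels, so $\mathrm dG_t=G_t\,\mathrm dX_t\,G_t$. Put $V_t=\beta_t+(1-t)\mathcal Sg_t$. Then
$$g_0=m,\qquad V_0=b,\qquad\mathrm dV_t=(1-t)\mathcal S(\mathrm dg_t).$$

Let $t_*$ be the first time at which $\|g_t-m\|=\frac12$ or $\|V_t-b\|=\frac\kappa2$, or $t_*=1$ if there is no such time. Write $v_t=\operatorname{Im}\beta_t$ and $\nu_t=-\operatorname{Im}g_t$. Up to $t_*$,
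$$v_t=\operatorname{Im}V_t+(1-t)\mathcal S\nu_t\ge\tfrac12\big(\kappa+(1-t)\mathcal S1\big).\tag{24}$$
In particular, the solution exists up to $t_*$. We stop all processes there.

**Brackets.** The partial trace is cyclic over $M_d$, so $\operatorname{Tr}_d(A_jZ)=\operatorname{Tr}_d(v_t^{-1/2}A_jZv_t^{1/2})$. Also $\|\operatorname{Tr}_dY\|_{\rm HS}^2\le d\|Y\|_{\rm HS}^2$. By (12), the bracket of $\int\operatorname{Tr}(Z\,\mathrm dX)$ with its conjugate grows at rate at most
$$d\,\big\langle v_t^{-1}\mathcal S\Pi(Zv_tZ^*)\big\rangle .$$

Take $Z=G_t$, or $Z=G_tx_tG_t$ with $x_t$ adapted and $\|x_t\|_{v_t}\le3$. By (4), the rate is at most
$$9d\,\langle v_t^{-1}\mathcal S\nu_t\rangle=-9d\,\frac{\mathrm d}{\mathrm dt}\log\det v_t .$$
By (4), $1=\nu_0\le v_0^{-1}$, and by (24), $v_t\ge1/(2N)$. So the martingales
$$\int\operatorname{Tr}(G_t\,\mathrm dX_t)\qquad\text{and}\qquad N\int\langle x_t\,\mathrm dg_t\rangle$$
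have total bracket at most $9d^2\log(2N)$.

By (24), the admissible choices of $x_t$ include $c-V_t$, and also $\kappa e$ and $(1-t)\mathcal Se$ for matrix units $e$. For the last choice, use $|u^*\mathcal S(e)v|^2\le(u^*\mathcal S(1)u)(v^*\mathcal S(1)v)$. In particular, the bracket bound holds for every entry of $Kg_t$ and of $NV_t$.

Apply the exponential martingale inequality to these finitely many martingales. Outside an event whose probability is bounded as in (23), they all stay within $K/(4d)$ of their initial values. On this good event neither stopping condition is met, and $\beta_1=V_1$.

**Conclusion.** Put
$$U_t=L_{X_t}(\beta_t)+N\langle(c-\beta_t)g_t\rangle-\tfrac N2(1-t)\langle g_t\,\mathcal Sg_t\rangle .$$
We have $\mathrm dL_{X_t}(\beta_t)=-\operatorname{Tr}(G_t\,\mathrm dX_t)+\frac N2\langle g_t\,\mathcal Sg_t\rangle\mathrm dt$. Itô's formula therefore gives
$$\mathrm dU_t=-\operatorname{Tr}(G_t\,\mathrm dX_t)+N\langle(c-V_t)\,\mathrm dg_t\rangle-\frac1{2K}\big\langle\mathrm d(Kg_t)\,\mathrm d(NV_t)\big\rangle .$$
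By the Kunita–Watanabe inequality, the last term has total variation at most $C_d\log N/K\le C_dK$. So $|U_1-U_0|\le C_dK$ on the good event.

By (6), $U_0=L_{\mathcal X}(b)+N\langle(c-b)m\rangle$. Apply Lemma 6 to $\mathcal X$ with $\beta=b$, and to $X$ with $\beta=\beta_1$. Since $\nu_1\le\frac32$, we get
$$|\operatorname{Im}(L_{\mathcal X}(c)-U_0)|+|\operatorname{Im}(L_X(c)-U_1)|\le CdK .$$
This proves (23). Taking $c=c_\varepsilon$ and using Fatou's lemma gives the tail bound for $h(E)$, and then for the left limits $h(E-)$.

Choose at most $dN$ points such that $n_{\mathcal X}$ varies by at most $1$ on each complementary open interval. By monotonicity, $\sup_E|h(E)|$ is at most $1$ plus the maximum of $|h(E)|$ and $|h(E-)|$ over these points. A union bound gives $\mathbb E\sup_E|h(E)|\le C_d\log N$. $\square$

## 7. Proofs of the corollaries

**Proof of Corollary 3(a).** The selfadjoint linearisation trick [An, BMS] writes $P=a-u^*Q^{-1}u$. Here $a=a^*$, $u$ and $Q=Q^*$ have entries of degree at most one, and $Q$ has a polynomial inverse. The matrix
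$$\begin{pmatrix}a-E&u^*\\u&Q\end{pmatrix}$$
is congruent to $(P-E)\oplus Q$. Evaluated at $(W,D)$, it is a model whose size depends only on $P$.

Sylvester's law of inertia holds in finite von Neumann algebras. So the counting function of this matrix at $0$ equals $n_P(E)+n_Q(0)$, both at $(W,D)$ and at $(s,D)$.

Scaling $W$ or $s$ down to $0$ keeps $Q$ invertible. Its positive spectral projection then moves continuously in norm and has constant trace. Hence $n_Q(0)$ is the same in both evaluations. The pointwise claims follow from Theorem 2, and the supremum is handled as in Section 6. $\square$

**Proof of Corollary 3(b).** By the linearisation above, it suffices to treat $B=A_0\otimes1$. Then $m$ and $\sigma^2$ do not depend on $N$. By (1), $m$ is a semialgebraic function of $b$. So is $e^{4\sigma^2(b)}$, which is a ratio of determinants.

We use three standard facts [BCR]. Semialgebraic families admit semialgebraic selections. A semialgebraic function of one variable has one-sided limits in the extended reals. A positive one is asymptotic at $0$ to a positive constant times a rational power.

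By Lemma 5, choose $w(\varepsilon,\kappa)$ semialgebraically with $\mu(c_\varepsilon+iw)=\kappa w^{-1}$, for $0<\kappa<1$. Then
$$F(\kappa)=\lim_{\varepsilon\downarrow0}e^{4\sigma^2(c_\varepsilon+iw(\varepsilon,\kappa))}\in[1,\infty]$$
is semialgebraic. By (22), $F(1/N)$ is finite and
$$\operatorname{dist}_2\big(\pi h(E),\mathcal N(0,\tfrac14\log F(1/N))\big)\le C_d .$$
Hence $F$ is finite near $0$, and $\frac14\log F(\kappa)=\gamma\log(1/\kappa)+O(1)$ for a rational $\gamma\ge0$. $\square$

**Proof of Corollary 4.** A related irreducibility argument is used in [GHW]. Let $\eta=\operatorname{Im}z>0$. Since $B=0$, we have $m=b_0^{-1}$, and therefore
$$\sum_j(A_jm)^2=zm-1,\qquad\mu=my_0m^*=m^*y_0m,\qquad y_0=\eta+\mathcal S\mu.\tag{25}$$
Put $H_j=y_0^{-1/2}A_jmy_0^{1/2}$ and $H_j'=y_0^{-1/2}A_jm^*y_0^{1/2}$. Then
$$\sum_jH_jH_j^*=\sum_jH_j'H_j'^*=1-\eta y_0^{-1}.\tag{26}$$

*Boundedness.* By (26), $\|\sum_jH_j^2\|\le\sum_j\|H_j\|_{\rm HS}^2\le d$. By (25), the eigenvalues of $m$ have modulus at most $(d+1)/|z|$. This bounds $\langle\mu\rangle$, and then also
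$$\langle(\operatorname{Re}m)^2\rangle=\operatorname{Re}\langle m^2\rangle+\langle\mu^2\rangle .$$
So $m$ and $m^{-1}=z-\mathcal Sm$ are bounded for $z$ in a compact subset of $\mathbb C\setminus\{0\}$.

*Irreducibility.* At any limit point $(z,m)$ with $z\neq0$, the family $(A_jm)$ is irreducible. Indeed, by (25), a common invariant subspace is invariant under $m$. It is then invariant under $m^{-1}$, and so under every $A_j$.

By (25), $\mu\ge\sum_j(A_jm)^*\mu(A_jm)$. The kernel of any limit point of $\mu/\langle\mu\rangle$ is therefore invariant under the limiting $A_jm$, and so it is zero. By compactness, $\lambda_{\min}(\mu)\asymp\langle\mu\rangle$. Now (2) gives the first claim.

*The variance.* Let $E$ be as in the second claim, and let $z=E+i\eta$ with $\eta\downarrow0$. Then $\mu\asymp1$ and $y_0\asymp1$. The two maps that define $\Gamma(z,\bar z)$ and $\Gamma(z,z)$ are similar, respectively, to
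$$\mathcal Kx=\sum_jH_jxH_j^*,\qquad\mathcal K'x=\sum_jH_jxH_j'^* .$$

Consider a limit point at $\eta=0$. There $\mathcal K$ is positive and unital. By (25), it preserves the faithful positive functional $\langle y_0^{1/2}\mu y_0^{1/2}\,\cdot\,\rangle$. If $\mathcal K'x=x$, then
$$\sum_j(H_jx-xH_j')(H_jx-xH_j')^*=\mathcal K(xx^*)-xx^* .$$
Applying the functional gives $H_jx=xH_j'$ for all $j$. If $x\ne0$, irreducibility makes $x$ invertible. Then $\sum_jH_j^2$ and $\sum_jH_j'^2$ have equal traces, so $E\langle m\rangle=E\langle m^*\rangle$. This contradicts $\mu>0$, so $1$ is not an eigenvalue of $\mathcal K'$.

The same computation with $H_j$ in place of $H_j'$ shows that the fixed points of $\mathcal K$ are scalars. Since $\mathcal K$ is a contraction, its eigenvalue $1$ is algebraically simple.

For small $\eta>0$, the spectral radius of the positive map $\mathcal K$ is an eigenvalue. By (26), its distance from $1$ is of order $\eta$. By compactness, the other eigenvalues of $\mathcal K$, and all those of $\mathcal K'$, stay away from $1$. Hence
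$$\sigma^2(E+i\eta)=\tfrac12\log(1/\eta)+O(1).$$
Apply (22) with $w=1/N$ and $c=c_\varepsilon$, and let $\varepsilon\downarrow0$. The right side is $O(1)$, so $\gamma(E)=\frac12$. $\square$

## References

- [An] G. Anderson, *Convergence of the largest singular value of a polynomial in independent Wigner matrices*, Ann. Probab. 41 (2013).
- [BCDF] S. Belinschi, M. Capitaine, S. Dallaporta, M. Février, *Fluctuations of the Stieltjes transform of the empirical spectral distribution of selfadjoint polynomials in Wigner and deterministic diagonal matrices*, arXiv:2107.10031.
- [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- [BM] M. Banna, T. Mai, *Hölder continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information*, arXiv:1809.11153.
- [BMP] P. Bourgade, K. Mody, M. Pain, *Optimal local law and central limit theorem for β-ensembles*, Comm. Math. Phys. 390 (2022).
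- [BMS] S. Belinschi, T. Mai, R. Speicher, *Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem*, J. Reine Angew. Math. 732 (2017).
- [Br] L. G. Brown, *Lidskii's theorem in the type II case*, in Geometric Methods in Operator Algebras (Kyoto, 1983), 1986.
- [CFLW] T. Claeys, B. Fahs, G. Lambert, C. Webb, *How much can the eigenvalues of a random Hermitian matrix fluctuate?*, Duke Math. J. 170 (2021).
- [CMS] C. Cacciapuoti, A. Maltsev, B. Schlein, *Bounds for the Stieltjes transform and the density of states of Wigner matrices*, Probab. Theory Related Fields 163 (2015).
- [CN] B. Collins, M. Nagatsu, *Smooth multi-trace statistics of classical ensembles*, arXiv:2602.04614.
- [DMB] M. Diaz, J. Mingo, S. Belinschi, *On the global fluctuations of block Gaussian matrices*, arXiv:1711.07140.
- [EKN] L. Erdős, T. Krüger, Y. Nemish, *Local laws for polynomials of Wigner matrices*, J. Funct. Anal. 278 (2020).
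- [EL] L. Erdős, J. Lee, *Mesoscopic eigenvalue statistics for correlated random matrices*, arXiv:2607.05848.
- [GHW] A. Guionnet, J. Huang, X. Wang, *Bulk universality for polynomials of Wigner matrices*, arXiv:2612.10014.
- [GT] F. Götze, A. Tikhomirov, *The rate of convergence for spectra of GUE and LUE matrix ensembles*, Cent. Eur. J. Math. 3 (2005).
- [Gui] A. Guionnet, *Large deviations upper bounds and central limit theorems for non-commutative functionals of Gaussian large random matrices*, Ann. Inst. H. Poincaré Probab. Statist. 38 (2002).
- [Gus] J. Gustavsson, *Gaussian fluctuations of eigenvalues in the GUE*, arXiv:math/0401076.
- [HL] J. Huang, B. Landon, *Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general β and potentials*, Probab. Theory Related Fields 175 (2019).
- [HRS] J. W. Helton, R. Rashidi Far, R. Speicher, *Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints*, IMRN (2007).
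- [KN] T. Krüger, Y. Nemish, *Mesoscopic spectral CLT for block correlated random matrices*, arXiv:2303.17020.
- [LLS] B. Landon, P. Lopatto, P. Sosoe, *Single eigenvalue fluctuations of general Wigner-type matrices*, arXiv:2105.01178.
- [SW] P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. 24 (2019).
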